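\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}\newcommand{\Er}{\mathcal E}\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}\newcommand{\Fav}{\operatorname{Fav}}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\begin{document}

\title[The limit law for Buffon's needle]{The limit law for Buffon's needle landing near a planar Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost every projection of the $n$-th generation of the Sierpinski gasket, or of the four-corner Cantor set, has length asymptotic to $c(\theta)/n$. The number of pieces met by the needle obeys an exponential limit law, and the limiting projection has exact Hausdorff gauge $r\log\frac1r\log\log\log\frac1r$. We also prove that Garnett's corner Cantor set with sidelengths $\ell_n$, where $\frac14\le\ell_{n+1}/\ell_n\le\rho<\frac12$, has positive Favard length if and only if $\sum 4^{-n}/\ell_n<\infty$. Finally, we obtain self-similar sets whose Buffon needle probability is asymptotic to $c/n$.
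\end{abstract}
\maketitle

\section{{\bf Introduction}}

Take $L\ge3$ points $c_1,\dots,c_L$ of the plane, not all on a line, with convex hull $\Delta$, and take lengths $1=\ell_0>\ell_1>\cdots$. Put $K_0=\Delta$. To pass from $K_n$ to $K_{n+1}$, replace each copy $x+\ell_n\Delta$ by the $L$ copies $x+(\ell_n-\ell_{n+1})c_i+\ell_{n+1}\Delta$. Let $K=\bigcap K_n$. If $\ell_n=L^{-n}$, then $K$ is a union of $L$ homothetic copies of itself. When these are disjoint we call $K$ a \emph{separated self-similar set}. The vertices of a triangle give the Sierpinski gasket of dimension $1$, and those of a square give the four-corner set. The square with variable ratios gives the sets of Garnett \cite{G}. Write $\pi_\theta x=x\cdot(\cos\theta,\sin\theta)$. The Favard length, or Buffon needle probability, is $\Fav(E)=\frac1\pi\int_0^\pi|\pi_\theta E|\,d\theta$.

For separated self-similar sets, Besicovitch's projection theorem \cite[Theorem 18.1]{M2} gives $|\pi_\theta K_n|\to0$ for almost every $\theta$. Peres and Solomyak \cite{PS} began the study of the rate. For the four-corner set, Nazarov, Peres and Volberg \cite{NPV} proved $\Fav(K_n)\le C_pn^{-p}$ for $p<1/6$, and Marshall \cite{Mar} reached $p<1/5$. Bond and Volberg obtained a power law for the gasket \cite{BV1} and the bound $Ce^{-c\sqrt{\log n}}$ in general \cite{BV2}. For each $p<1$, a special self-similar set with rotations and with decay $O(n^{-p})$ is built in \cite{JMMR}. From below there is Mattila's bound $c/n$ \cite{M1}, which Bateman and Volberg \cite{BaV} raised to $c\log n/n$ for the two classical examples. The order $1/n$ has been established for \emph{random} Cantor sets; see \cite{PS} and Chang, Shmerkin and Suomala \cite{CSS}.

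For Garnett's sets even the qualitative question, when is $\Fav(K)>0$, is a well-known problem \cite[Problem 7]{M4}. Put $a_n=L^{-n}/\ell_n$. The condition $\sum a_n<\infty$ is sufficient \cite{M1}, and $\Fav(K)=0$ if $a_n$ tends to zero extremely slowly \cite{PS}. Chang, D\k{a}browski and Del Nin \cite{CDD} recently showed that the condition becomes necessary, almost surely, if the pieces are randomly rotated.

Here is the heuristic behind the random results. The pieces of $K_n$ that meet a fixed needle form a population, in which each member has one child on average. If the members reproduced independently, with variance $\sigma$, the theorems of Kolmogorov and Yaglom \cite[Chapter I]{AN} would apply. The population would survive $n$ generations with probability about $2/(\sigma n)$, and would then have an exponentially distributed size of order $n$. In our sets nothing is independent, and in some directions the pieces even tile. We show that in almost every direction the heuristic is nevertheless exact.

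The reason is as follows. When the needle turns, the shadows of two distant pieces slide across each other while hardly changing shape. They can be correlated for a substantial part of this motion only if they share large Fourier coefficients, and an $L^4$ estimate excludes this for most directions. So the variances add (Section \ref{sec:fourier}). We must also know that the variance does not come from rare, huge jumps of the population. Section \ref{sec:prob} proves this by a second sliding argument, starting from a crude bound that is supplied by a theorem of Shmerkin \cite{Sh}. As in \cite{NPV,BV1}, we study $L^2$ norms of projections and discard bad directions, but we need no information about zeros of the Fourier transform.

Our results are these.

\begin{theorem}\label{th:law}
Let $K$ be a separated self-similar set. For almost every $\theta$ there is $\sigma(\theta)\in(0,\infty)$ such that
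$$\lim_{n\to\infty}n\,|\pi_\theta K_n|=\frac2{\sigma(\theta)}.$$
Moreover, let $y$ be uniformly distributed in $\pi_\theta K_n$, and let $\mathsf m_n(y)$ be the number of the $L^n$ copies of $\Delta$ in $K_n$ whose projections contain $y$. Then $\mathsf m_n(y)/n$ converges in distribution to the exponential law with mean $|\pi_\theta\Delta|\,\sigma(\theta)/2$.
\end{theorem}

\begin{theorem}\label{th:garnett}
Let the $c_i$ be the vertices of a triangle $(L=3)$ or of a square $(L=4)$, and let $1/L\le\ell_{n+1}/\ell_n\le\rho<1/2$ for all $n$. Then $\Fav(K)>0$ if and only if $\sum_na_n<\infty$.
\end{theorem}

For the square, $K$ has positive analytic capacity exactly when $\sum a_n^2<\infty$; see \cite{M3,MTV}. So in this family positive Favard length implies positive analytic capacity, as the open half of Vitushkin's conjecture predicts. The other half, for which explicit counterexamples were built in \cite{JM,JoM}, fails already for the corner set with $\ell_n=(n+2)4^{-n}/2$.

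In \cite[Theorem 2]{NPV}, typical projections of the four-corner set were shown to be null for the gauge $r(\log\frac1r)^c$, $c<1/6$. The exact gauge is the following.

\begin{theorem}\label{th:gauge}
Let $K$ be a separated self-similar set, and let $\psi(r)=r\log\frac1r\log\log\log\frac1r$. Then $0<\mathcal H^\psi(\pi_\theta K)<\infty$ for almost every $\theta$.
\end{theorem}

By \cite{BaV}, the limit in Theorem \ref{th:law} cannot always be integrated to a finite limit of $n\Fav(K_n)$. For suitable digits it can, and so Mattila's bound is attained by self-similar sets.

\begin{theorem}\label{th:mean}
For every sufficiently large perfect square $L$ there is a separated self-similar set with
$$\lim_{n\to\infty}n\Fav(K_n)=\frac2\pi\int_0^\pi\frac{d\theta}{\sigma(\theta)}\in(0,\infty).$$
\end{theorem}

\section{{\bf The Fourier-analytic part}}\label{sec:fourier}

\subsection{The setup}
This section leads to Proposition \ref{variance}, which says that distinct pieces reproduce almost without correlation. We assume only that
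$$L^{-1}\le\ell_{k+1}/\ell_k\le L^{-1/2}$$
and that distinct pieces of $K$ of generation $k$ are at distance $\gtrsim\ell_k$. All four theorems fall under these assumptions. Note that $a_k$ is nonincreasing. Implicit constants may depend on the $c_i$ and on the separation constant. After a similarity, $c_1=0$ and $|c_i|\le1/4$.

Let $\mu^{(k)}$ be the law of $\sum_{j\ge k}(\ell_j-\ell_{j+1})c_{i_j}$ for independent uniform digits $i_j$. Let $K^{(k)}$ be its support, and let $\nu^{(k)}=\pi_\theta\mu^{(k)}$. We drop the index when $k=0$, and we usually suppress $\theta$. The \emph{tail} $\ell_k^{-1}K^{(k)}$ satisfies the same assumptions as $K$, with the same constants. A word $w$ of length $|w|=k$ labels a piece $x_w+K^{(k)}$, which contains $x_w$. Its projected measure $\nu_w$ is a translate of $L^{-k}\nu^{(k)}$.

We now turn the projection into a martingale. Fix a smooth even probability density $u$ which is positive exactly on $(-1,1)$, and let $U_0,U_1,\dots$ be independent with density $u$. Let $\varphi_n$ be the density of $\sum_{j\ge n}\ell_jU_j$. It is positive exactly for $|y|<r_n:=\sum_{j\ge n}\ell_j\le3\ell_n$, and $\varphi_n\approx1/\ell_n$ on $[-\ell_n,\ell_n]$. Put
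$$f^w_n=\nu_w*\varphi_n,\qquad f_n^{w*}(y)=\ell_n^{-1}\nu_w([y-10\ell_n,y+10\ell_n]).$$
Then $f^w_n,f^w_{n+1}\lesssim f^{w*}_n$. Let $Y_0$ be distributed according to Lebesgue measure on $\R$, and let $Y_{n+1}=Y_n+\ell_nU_n$. The symbol $\E$ denotes integration in $Y_0$ and in all the $U_j$, and $\F_n$ is generated by $Y_0,\dots,Y_n$. Every $Y_n$ is Lebesgue distributed, and
$$Z^w_n:=f^w_n(Y_n)$$
is a nonnegative martingale with $\E Z_n^w=L^{-|w|}$. Its increments are $G^w_n=Z^w_{n+1}-Z^w_n$. For the empty word we write $f_n,Z_n,G_n$. Define
$$p_{k,n}=\sum_{|w|=k}|\{f^w_n>0\}|,\qquad p_n=p_{0,n},\qquad V_{k,n}=\sum_{|w|=k}\E(G^w_n)^2 .$$
The numbers $p_{k,n}$ decrease in $n$, and $p_n$ is the length of the $r_n$-neighborhood of $\pi_\theta K$. By Plancherel's theorem,
\begin{equation}\label{planch}
\E\,G^w_nG_n^{w'}=\frac1{2\pi}\int\hat\nu_w\overline{\hat\nu_{w'}}\,\omega_n,\qquad
\omega_n(t)=\hat\varphi_{n+1}(t)^2\bigl(1-\hat u(\ell_nt)^2\bigr),
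\end{equation}
and $0\le\omega_n(t)\lesssim\min\{(\ell_nt)^2,(\ell_nt)^{-2}\}$.

Two points at distance $d$ have projections within $r$ of each other for a set of angles of measure $\lesssim r/d$. Sorting pairs by the generation in which they separate, we get the usual energy bounds
\begin{equation}\label{energy}
\sum_{\substack{|w|=|w'|=k\\ w\ne w'}}\frac{L^{-2k}}{|x_w-x_{w'}|}\lesssim\sum_{i=0}^ka_i,\qquad
\int_0^\pi\sum_{|w|=k}\|f_n^{w*}\|_2^2\,d\theta\lesssim\sum_{i=k}^na_i .
\end{equation}

Two further facts are proved in Section \ref{sec:lemmas}. The first is that, for some $\kappa\in(0,1]$, the natural measures of $K$ and of all its tails satisfy
\begin{equation}\label{L4}
\int_{|\xi|\le R}|\hat\mu(\xi)|^4\,d\xi\lesssim R^{1-\kappa},\qquad R\ge1 .
\end{equation}
The second describes the sliding of shadows.

\begin{lemma}\label{slide}
Let $F_\theta\ge0$ be supported in $[-d,d]$, with $\|F_\theta-F_{\theta'}\|_\infty\le D|\theta-\theta'|$. Suppose that $\int F_\theta\le B$ for $\theta\in\Theta$. If $e\in\R^2$ and $|e|\ge2d$, then
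$$\int_\Theta F_\theta(\pi_\theta e)\,d\theta\lesssim\frac1{|e|}\Bigl(B+\frac{Dd^2}{|e|}\Bigr).$$
\end{lemma}

\subsection{The variances add}
For $1\le h\le n/9$ put
$$\Er_{n,h}=\sum_{|w|=|w'|=n-7h}\E\,\Bigl|\E[G^w_nG^{w'}_n\mid\F_{n-9h}]-\delta_{ww'}V_{n-7h,n}Z^w_{n-9h}\Bigr| .$$

\begin{prop}\label{variance}
We have $\Er_{n,h}\le nL^{-\kappa h/12}$ outside a set of directions of measure $\lesssim L^{-\kappa h/12}$.
\end{prop}

\begin{proof}
We may take $h$ large. Put $j=n-9h$ and $k=n-h$. Let $\chi$ be the density of $Y_n-Y_j$, so that $\E[\Gamma(Y_n)\mid\F_j]=(\Gamma*\chi)(Y_j)$. Since $\|\chi'\|_1\lesssim1/\ell_j$, a function $\Gamma$ supported in an interval of length $d$ satisfies
\begin{equation}\label{smooth}
\|\Gamma*\chi\|_1\le\Bigl|\int\Gamma\Bigr|+C\frac d{\ell_j}\|\Gamma\|_1 .
\end{equation}
Define $\Gamma_{ww'}$ by $\E[G^w_nG^{w'}_n\mid\F_n]=\Gamma_{ww'}(Y_n)$.

\emph{Diagonal terms.} The function $\Gamma_{ww}-V_{n-7h,n}f_n^w$ has integral zero, and its support has diameter $\lesssim\ell_{n-7h}\le L^{-h}\ell_j$. By \eqref{smooth}, the diagonal terms add up to at most $CL^{-h}V_{n-7h,n}\le CL^{-h}\|f_{n+1}\|_2^2$. By \eqref{energy}, the integral of this in $\theta$ is $\lesssim nL^{-h}$.

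\emph{Off-diagonal terms.} Split the pieces $w\ne w'$ into pieces $v,v'$ of generation $k$. Then $e=x_v-x_{v'}$ has length $\gtrsim\ell_{n-7h}$, and
$$\int\Gamma_{vv'}=L^{-2k}A_\theta(\pi_\theta e),\qquad\text{where}\quad \hat A_\theta=|\hat\nu^{(k)}|^2\omega_n .$$
The function $A_\theta$ is supported in $|y|\le C\ell_k$, and $|\partial_\theta A_\theta|\lesssim\ell_k\ell_n^{-2}$. Let $\tilde\mu$ be the measure of the tail $\ell_k^{-1}K^{(k)}$. By Cauchy--Schwarz, Plancherel, polar coordinates, and \eqref{L4} on dyadic annuli,
$$\int_0^\pi\|A_\theta\|_1^2\,d\theta\lesssim\int_{\R^2}|\hat{\tilde\mu}(\xi)|^4\,\omega_n(|\xi|/\ell_k)^2\,\frac{d\xi}{|\xi|}\lesssim(\ell_k/\ell_n)^{-\kappa}\le L^{-\kappa h/2}.$$
So the complement of $\Theta=\{\theta:\|A_\theta\|_1\le L^{-\kappa h/6}\}$ has measure $\lesssim L^{-\kappa h/6}$.

Next, $\|\Gamma_{vv'}\|_1\le\|f^v_{n+1}\|_2^2\lesssim L^{-2k}/\ell_n$, and $\Gamma_{vv'}=0$ unless $|\pi_\theta e|\le C\ell_k$. Thus \eqref{smooth} gives $\|\Gamma_{vv'}*\chi\|_1\le L^{-2k}F_\theta(\pi_\theta e)$, where
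$$F_\theta=|A_\theta|+\frac{C\ell_k}{\ell_j\ell_n}\mathbf 1_{[-C\ell_k,C\ell_k]} .$$
Lemma \ref{slide} applies with
$$B\lesssim L^{-\kappa h/6}+\frac{\ell_k^2}{\ell_j\ell_n}\lesssim L^{-\kappa h/6},\qquad
\frac{Dd^2}{|e|}\lesssim\frac{\ell_k^3}{\ell_n^2\ell_{n-7h}}\le L^{-h}.$$
Summing over $v,v'$ by \eqref{energy}, we find $\int_\Theta\Er_{n,h}\,d\theta\lesssim nL^{-\kappa h/6}$. Chebyshev's inequality finishes the proof.
\end{proof}

Summing over the pairs that lie in a common piece of generation $k$, we obtain in particular
\begin{equation}\label{VV}
|V_{k,n}-V_{n-7h,n}|\le\Er_{n,h},\qquad k\le n-7h .
\end{equation}

\subsection{The constant $\sigma(\theta)$}
In the self-similar case $V_{k,n}=M_{n-k}$, where
$$M_n=\E G_n^2=\|f_{n+1}\|_2^2-\|f_n\|_2^2 .$$

\begin{cor}\label{sigma}
For a separated self-similar set, $\sigma(\theta):=\lim M_n(\theta)$ exists and lies in $(0,\infty)$ for almost every $\theta$. Moreover, $|M_n-\sigma|\le L^{-\kappa n/200}$ outside a set of measure $\lesssim L^{-\kappa n/200}$.
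\end{cor}

\begin{proof}
Compare both $M_n$ and $M_{n+1}$ with $M_{7h}$, $h=\lfloor n/9\rfloor$, using \eqref{VV}. We get $|M_{n+1}-M_n|\lesssim nL^{-\kappa n/108}$ outside a set of measure $\lesssim L^{-\kappa n/108}$. This gives the stated estimate, and also exponentially fast convergence almost everywhere. If $\sigma(\theta)=0$ at a point of such convergence, then $\|f_n\|_2$ is bounded, and so $|\pi_\theta K|>0$. But $K$ is purely unrectifiable and has finite length. By Besicovitch's theorem these directions form a null set.
\end{proof}

\section{{\bf The probabilistic part}}\label{sec:prob}

\subsection{Tame generations}
Put $\eta=1/16$ and $\gamma=1/200$, and let $\e>0$ be a sufficiently small absolute constant. In this section $N$ is large and $a_N\ge N^{-2}$. We write $X\lessapprox X'$ for $X\lesssim N^{C\e}X'$ with an absolute $C$. Set
$$h=\Bigl\lceil\frac{400}\kappa\log_LN\Bigr\rceil,\qquad m=9h,\qquad H=\lfloor N^{3/4}\rfloor,\qquad v_n=V_{n-7h,n}.$$
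Given $\theta$, call an integer $n\in[m,N]$ \emph{tame} if
\begin{itemize}
\item[(T1)] $\Er_{n,h}\le N^{-10}$;
\item[(T2)] $N^{-\e}a_n\le v_n\le N^\e a_n$;
\item[(T3)] $\nu^{(n-m)}(I)\le N^\e\ell_n/\ell_{n-m}$ for every interval $I$ of length $\ell_n$.
\end{itemize}
By Proposition \ref{variance}, (T1) holds for all $n\in[m,N]$ outside a set of directions of measure $\lesssim N^{-10}$.

Let $n$ be tame, $j=n-m$ and $|w|\le j$. The pieces of generation $j$ that contribute to $Z^w_n$ or $Z^w_{n+1}$ project to within $10\ell_j$ of $Y_j$. Hence (T3) gives
\begin{equation}\label{growth}
Z^w_n+Z^w_{n+1}\lesssim N^\e f^{w*}_j(Y_j).
\end{equation}

\subsection{A first estimate of the shadow}

\begin{lemma}\label{crude}
Let $\mathcal N\subset[k+m,n_1]$ be a nonempty set of tame integers. Then
$$p_{k,n_1}\lesssim N^{2\e}\Big/\sum_{n\in\mathcal N}v_n .$$
\end{lemma}

\begin{proof}
For $\lambda\gtrsim N^{-2}$, $|w|=k$, $n\in\mathcal N$ and $j=n-m$, let
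$$A_n^w(\lambda)=\{f_j^w\ge\lambda,\ f^{w*}_j\le N^\e\lambda\}.$$
Put $\Lambda=N^{2\e}\lambda$ and $\Phi(z)=\Lambda(1-e^{-z/\Lambda})$. The decrements $\E\Phi(Z_n^w)-\E\Phi(Z^w_{n+1})$ are nonnegative, and their sum over $w$ and $n$ is at most $1$. By Taylor's formula and \eqref{growth}, each decrement is $\gtrsim\Lambda^{-1}\E[(G^w_n)^2;\,Y_j\in A^w_n(\lambda)]$. So (T1) yields
\begin{equation}\label{levels}
\sum_{n\in\mathcal N}v_n\sum_w|A_n^w(\lambda)|\lesssim\frac{\Lambda+N^{-9}}\lambda\lesssim N^{2\e}.
\end{equation}

If $f^{w*}_j(y)\ge\lambda$, then $f^w_j\ge c\lambda$ on an interval of length $\ell_j$ within $10\ell_j$ of $y$. Therefore
$$|\{f_j^{w*}\ge\lambda\}|\lesssim|\{f^w_j\ge c\lambda\}|\le|A^w_n(c\lambda)|+|\{f_j^{w*}\ge cN^\e\lambda\}|.$$
On $\{f^w_j>0\}$ we have $f_j^{w*}\ge a_j\ge N^{-2}$. Start from $\lambda=N^{-2}$ and iterate $O(1/\e)$ times, until $\lambda\ge N^3$. The last level sets have total measure $\lesssim N^{-3}$. Thus $p_{k,j}$ is bounded by $O(N^{-3})$ plus a constant times $O(1/\e)$ sums of the form $\sum_w|A_n^w(\lambda)|$. Now multiply by $v_n$, sum over $\mathcal N$, and use \eqref{levels} and $p_{k,n_1}\le p_{k,j}$.
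\end{proof}

The next lemma will show that small populations die quickly.

\begin{lemma}\label{small}
If $n\ge k+5$ and $\lambda>0$, then $p_n\le|\{f_k\ge\lambda\}|+C\lambda\,p_k\,p_{k,n}$.
\end{lemma}

\begin{proof}
Here $r_n\le\ell_k/4$. Partition $\R$ into intervals of length $\ell_k/4$, and consider those intervals $I$ that contain a point $y$ with $f_n(y)>0$ and $f_k(y)<\lambda$. They lie in $\{f_k>0\}$, so there are at most $4p_k/\ell_k$ of them. If $|w|=k$ and $\{f^w_n>0\}$ meets such an $I$, then $\nu_w$ is supported within $\ell_k$ of $y$. Since $f_k(y)<\lambda$, there are $\lesssim\lambda\ell_kL^k$ such words for each $I$. Each of them has $|\{f_n^w>0\}|=L^{-k}p_{k,n}$.
\end{proof}

\subsection{Large jumps carry little variance}
Put
$$T_n=\E\bigl[G_n^2;\ |G_n|>a_nN^{1-\eta}\bigr].$$

\begin{lemma}\label{jumps}
Let $11H\le n\le N$. Suppose that $a_{n-11H}\le2a_n$ and $\sum_{i\le n}a_i\lesssim N^{1+4\e}a_n$. Let $\Theta$ be the set of directions for which $n$, and at least half of the integers in $[n-H/2,n-H/4]$, are tame. Then
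$$\int_\Theta T_n\,d\theta\lessapprox a_nN^{-\eta}.$$
\end{lemma}

\begin{proof}
Write $a=a_n$, $j=n-m$ and $k=n-H$. Pieces $w$ of generation $k$ will be called clusters, and pieces $W$ of generation $n-11H$ will be called groups.

\emph{Step 1: selecting a few clusters.} We define an $\F_j$-measurable family $\cS$. If $Z_j>aN^{1+\eta}$, it is empty. Otherwise it consists of the clusters $w$ such that $Z^w_j\ge aHN^{-\eta}$ and the group $W\supset w$ satisfies $f^{W*}_j(Y_j)\le aHN^\eta$. Clearly $\#\cS\le N^{1+2\eta}/H$. Also
$$\E\sum_{w\notin\cS}Z_j^w\le\frac{\|f_j\|_2^2}{aN^{1+\eta}}+aHN^{-\eta}p_{k,j}+\frac{C\sum_W\|f_j^{W*}\|_2^2}{aHN^\eta}.$$
On $\Theta$ we have $p_{k,j}\lessapprox1/(aH)$ by Lemma \ref{crude}. Together with \eqref{energy}, this shows that the right side has integral $\lessapprox N^{-\eta}$ over $\Theta$. Let $G'=\sum_{w\notin\cS}G_n^w$. Since $\cS$ is $\F_j$-measurable, (T1) gives $\E(G')^2\le v_n\E\sum_{w\notin\cS}Z^w_j+N^{-10}$. Hence
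\begin{equation}\label{rest}
\int_\Theta\E(G')^2\,d\theta\lessapprox aN^{-\eta}.
\end{equation}

\emph{Step 2: a large jump needs two groups.} Let $X_W=\sum_{w\in\cS,\,w\subset W}|G_n^w|$ and $X=\sum_WX_W$. By \eqref{growth}, $X_W\lessapprox aHN^\eta$. On the event $X>aN^{1-\eta}/2$ we therefore have $\max_WX_W\le X/2$, and so $X^2\le2\sum_{W\ne W'}X_WX_{W'}$. By Cauchy--Schwarz, on this event
$$X^4\le4(\#\cS)^2Q,\qquad Q:=\sum(G^w_nG_n^{w'})^2,$$
where the sum is over all pairs of clusters lying in different groups. Thus
\begin{equation}\label{two}
\E\bigl[X^2;\ X>aN^{1-\eta}/2\bigr]\lesssim N^{6\eta}(aH)^{-2}\,\E Q .
\end{equation}

\emph{Step 3: different groups slide.} Write $G^w_n=L^{-k}g(Y_n-\pi_\theta x_w,U_n)$. Then $\E(G^w_nG_n^{w'})^2=L^{-4k}F_\theta(\pi_\theta e)$, where $e=x_w-x_{w'}$ and
$$F_\theta(y)=\iint g(z,U)^2g(z+y,U)^2\,u(U)\,dz\,dU .$$
For $|U|\le1$ we have $|e^{iUt}-\hat u(t)|^2\lesssim\min(1,t^2)\lesssim1-\hat u(t)^2$. By Plancherel's theorem and \eqref{planch}, it follows that $\int g(z,U)^2dz\lesssim L^kV_{k,n}$ for every such $U$. By \eqref{VV} and (T2), we get $\int F_\theta\lessapprox L^{2k}a^2$ on $\Theta$.

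Further, $F_\theta$ is supported in $|y|\le C\ell_k$, we have $|\partial_\theta F_\theta|\lesssim\ell_k\ell_n^{-4}$, and $|e|\gtrsim\ell_{n-11H}$. So in Lemma \ref{slide}
$$\frac{Dd^2}{|e|}\lesssim\frac{\ell_k^3}{\ell_n^4\,\ell_{n-11H}}\le\ell_k^{-2}L^{4H-5H}\lesssim L^{2k}a^2 .$$
That lemma and \eqref{energy} give $\int_\Theta\E Q\,d\theta\lessapprox a^2\sum_{i\le k}a_i\lessapprox a^3N$. Hence \eqref{two} has integral $\lessapprox aN^{6\eta-1/2}\le aN^{-\eta}$ over $\Theta$.

Finally $|G_n|\le X+|G'|$, so $T_n\le4\E[X^2;\,X>aN^{1-\eta}/2]+4\E(G')^2$. With \eqref{rest}, this proves the lemma.
\end{proof}

\subsection{The Laplace transform}
Let $g_n(s)=\E(1-e^{-sZ_n})$. This function increases in $s$ and decreases in $n$. Also $g_n(s)\le s$ and $g_n(\infty)=p_n$. It nearly obeys the recursion of a critical branching process.

\begin{lemma}\label{laplace}
Suppose that all $i\in[n-m,n]$ are tame, that $a_{n-m}\le2a_n$, and that $0<s\le N^{\gamma-1}/a_n$. Define $s'$ by $1/s'=1/s+v_n/2$. Then
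$$|g_{n+1}(s)-g_n(s')|\lessapprox s^2\Bigl(a_nN^{\gamma-\eta}+\sum_{i=n-m}^nT_i\Bigr).$$
\end{lemma}

\begin{proof}
Let $j=n-m$. For $j\le i\le n$ we have $\E G_i^2\lessapprox a_n$ by \eqref{VV}. Hence
$$\Lambda_i:=\E[G_i^2\min(1,s|G_i|)]\lessapprox a_nN^{\gamma-\eta}+T_i .$$
By Taylor's formula and the martingale property,
$$g_n(s)-g_{n+1}(s)=s^2\,\E\Bigl[G_n^2\int_0^1(1-t)e^{-s(Z_n+tG_n)}dt\Bigr].$$
The exponential differs from $e^{-sZ_j}$ by at most $\sum_{i=j}^n\min(1,s|G_i|)$. Moreover, $\E[G_n^2\min(1,s|G_i|)]\le\Lambda_n+\Lambda_i$. So by (T1) the last display equals
\begin{equation}\label{main}
\tfrac12s^2v_n\,\E[Z_je^{-sZ_j}]
\end{equation}
up to an admissible error. On the other hand,
$$g_n(s)-g_n(s')=\int_{s'}^s\E[Z_ne^{-tZ_n}]\,dt=\tfrac12s^2v_n\bigl(\E[Z_ne^{-sZ_n}]+O(sv_n)\bigr).$$
The second derivative of $ze^{-sz}$ is $O(s)$ for $z\ge0$. Replacing $Z_n$ by $Z_j$ therefore changes the last expectation by $O(s\sum_{i=j}^n\E G_i^2)\lessapprox sa_n\le N^{\gamma-1}$. Thus this difference, too, equals \eqref{main} up to an admissible error.
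\end{proof}

\section{{\bf Self-similar sets}}\label{sec:ss}

In this section $\ell_n=L^{-n}$, so $a_n=1$ and $v_n=M_{7h}$.

\subsection{The basic estimate}
Let $\Theta_N$ be the set of directions for which all $n\in[m,N]$ are tame and $|M_{7h}-\sigma|\le N^{-10}$. By Corollary \ref{sigma}, the last condition fails only on a set of measure $\lesssim N^{-10}$.

\begin{prop}\label{basic}
There is $\Theta_N'\subset\Theta_N$, with $|\Theta_N\setminus\Theta'_N|\lesssim N^{-\gamma}$, such that uniformly on $\Theta_N'$
\begin{align}
g_n(s)&=\frac1{1/s+\sigma n/2}+O(N^{-1-\gamma}),&&N/4\le n\le N,\quad 0<s\le N^{\gamma-1},\label{gn}\\
np_n&=2/\sigma+O(N^{-\gamma/5}),&&N/2\le n\le N.\label{pn}
\end{align}
\end{prop}

\begin{proof}
Let $n_0=\lfloor N^{0.9}\rfloor$. By Lemma \ref{jumps}, \eqref{energy} and Chebyshev's inequality, we can remove a set of measure $\lesssim N^{-\gamma}$ from $\Theta_N$ so that
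$$\sum_{i=n_0-m}^NT_i\lessapprox N^{1+\gamma-\eta},\qquad\E Z_{n_0}^2\le N^{0.9+\gamma}.$$
Apply Lemma \ref{laplace} repeatedly, going down from $n$ to $n_0$. We find $|g_n(s)-g_{n_0}(s_0)|\lessapprox N^{-1+3\gamma-\eta}$, where $1/s_0=1/s+(n-n_0)M_{7h}/2$. Next, $g_{n_0}(s_0)=s_0+O(s^2\E Z_{n_0}^2)$. Finally, $s_0$ differs from the main term of \eqref{gn} by $\lessapprox s^2n_0$. This proves \eqref{gn}.

Now take $s=N^{\gamma-1}$. The lower bound in \eqref{pn} follows from $p_n\ge g_n(s)$ and $\sigma\ge N^{-\e}/2$. For the upper bound, take $k=n-\lfloor N^{1-\gamma/4}\rfloor$ and $\lambda=N^{1-\gamma/2}$ in Lemma \ref{small}:
$$p_n\le\frac{g_k(s)}{1-e^{-s\lambda}}+C\lambda\,p_k\,p_{k,n}.$$
By Lemma \ref{crude}, the last term is $\lessapprox\lambda N^{-1}N^{\gamma/4-1}=N^{-1-\gamma/4}$. The first term is evaluated by \eqref{gn}.
\end{proof}

\subsection{Proof of Theorem \ref{th:law}}
We use the following case of a theorem of Shmerkin \cite[Theorem 1.11 and Lemma 1.7]{Sh}. \emph{Suppose that for some $R$ and infinitely many $n$, the $L^n$ points $\pi_\theta x_w$, $|w|=n$, are pairwise at least $L^{-Rn}$ apart. Then for every $\delta>0$ and every interval $I$ of length at most $1$,}
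\begin{equation}\label{shmerkin}
\nu(I)\le C(\theta,\delta)|I|^{1-\delta}.
\end{equation}
For $R=4$, the separation fails at level $n$ on a set of directions of measure $\lesssim L^{2n}L^{-3n}$. So \eqref{shmerkin} holds for almost every $\theta$. As $L^m$ is comparable to a fixed power of $N$, it implies (T3) for large $N$. Corollary \ref{sigma} gives (T2). By the Borel--Cantelli lemma, almost every $\theta$ lies in $\Theta_N'$ for all large $N=2^r$. Hence $np_n\to2/\sigma$.

The set $\pi_\theta K_n$ is a union of $L^n$ intervals. It contains $\pi_\theta K$ and lies in $\{f_n>0\}$. Therefore
\begin{equation}\label{sandwich}
p_{n+q}-6L^{-q}\le|\pi_\theta K_n|\le p_n .
\end{equation}
Taking $q=\lfloor\sqrt n\rfloor$ proves the first assertion.

By \eqref{gn}, $1-g_n(t/n)/p_n\to(1+\sigma t/2)^{-1}$ for $t>0$. So $f_n/n$, on the set $\{f_n>0\}$ with normalized length, converges in law to an exponential variable with mean $\sigma/2$. The set $\pi_\theta K_n$ fills a proportion $1-o(1)$ of $\{f_n>0\}$. It remains to show that $D_n=\mathsf m_n-|\pi_\theta\Delta|f_n$ tends to zero in $L^1$, for then $|\{|D_n|>\delta n\}|=o(1/n)$ for each $\delta>0$.

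By self-similarity and the triangle inequality, $\|D_n\|_1$ is nonincreasing. Let $\mu_n=L^{-n}\sum_{|w|=n}\delta_{x_w}$. We have $|\hat D_n(t)|\lesssim|\widehat{\pi_\theta\mu_n}(t)|\min(L^{-n}|t|,L^n/|t|)$ and $\int_{|\xi|\le R}|\hat\mu_n|^2\lesssim R+R^2L^{-n}$. Polar coordinates then give $\int_0^\pi\|D_n\|_2^2\,d\theta\lesssim1$. By Fatou's lemma, for almost every $\theta$ we have $\|D_n\|_1\le p_n^{1/2}\|D_n\|_2\to0$ along a subsequence. This is enough.\qed

\subsection{Proof of Theorem \ref{th:gauge}}
We follow the scheme used by Taylor \cite{T} for the planar Brownian path. Fix a direction that lies in $\Theta_N'$ for all large $N=2^r$. Constants may now depend on it.

We first estimate the tail of $f_N$. Let $q\in\{1,4\}$, $\beta=2/(q\sigma)$ and $R=\lfloor\sqrt r\rfloor$. Put
$$\Psi(x)=\int_0^x(1-e^{-\beta t})^Rdt=x+\sum_{i=1}^R(-1)^i\binom Ri\frac{1-e^{-i\beta x}}{i\beta}.$$
By \eqref{gn},
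$$N\int\Psi(f_N/N)=\sum_{i=0}^R(-1)^i\binom Ri\frac q{q+i}+O(2^RN^{-\gamma})=\binom{R+q}q^{-1}+O(2^RN^{-\gamma}).$$
We have $\frac14(x-\beta^{-1}\log R)_+\le\Psi(x)\le x$. Also $\Psi(x)\le xe^{-\sqrt R}$ for $x\le(2\beta)^{-1}\log R$. Taking $q=4$ and then $q=1$, we obtain
\begin{equation}\label{tails}
\int(f_N-CN\log r)_+\lesssim r^{-2},\qquad\int_{\{f_N\ge cN\log r\}}f_N\gtrsim r^{-1/2}.
\end{equation}

\emph{The measure is positive.} Let $\lambda=CN\log r$. Consider the maximal $L$-adic intervals $I$ with $L^{-N}\le|I|\le1$ and $\nu(I)\ge14\lambda|I|$. Their $3L^{-N}$-neighborhoods $I^+$ have bounded overlap, and
$$\nu(I)\le\int_{I^+}f_N\le7\lambda|I|+\int_{I^+}(f_N-\lambda)_+ .$$
So by \eqref{tails} their union has $\nu$-measure $\lesssim r^{-2}$, which is summable. For $L^{-N}\le|I|\le L^{-N/2}$ we have $\lambda|I|\approx\psi(|I|)$. Hence for $\nu$-almost every $y$, all small $L$-adic intervals $I\ni y$ satisfy $\nu(I)\lesssim\psi(|I|)$. The mass distribution principle gives $\mathcal H^\psi(\pi_\theta K)>0$.

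\emph{The measure is finite.} Call a word $w$ of length $N=2^r$ \emph{thick} if the interval of radius $7L^{-N}$ about $\pi_\theta x_w$ has $\nu$-measure at least $c'L^{-N}N\log r$. For small $c'$, only thick words contribute to the second integral in \eqref{tails}. So they form a proportion $\gtrsim r^{-1/2}$ of all words of length $N$.

Suppose that the digits of $x\in K$ in the positions $[N,2N)$ form a thick word. By self-similarity, the interval $I$ of radius $8L^{-2N}$ about $\pi_\theta x$ then has $\nu(I)\gtrsim\psi(|I|)$. Consider the points $x$ with a thick block for some $r_0\le r<r_1$. From their intervals choose a subcover of bounded overlap. It satisfies $\sum\psi(|I|)\lesssim1$.

The remaining points form a union of pieces of generation $N_1=2^{r_1}$. The blocks are independent, so these pieces have total mass $P\le\exp(-c(\sqrt{r_1}-\sqrt{r_0}))$. By \eqref{pn}, the projection of each is covered by $\lesssim L^{N_1}/N_1$ intervals of length $L^{-2N_1}$. These intervals contribute $\lesssim P\log r_1$ to $\sum\psi(|I|)$. Let $r_1\to\infty$, and then $r_0\to\infty$.\qed

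\subsection{Proof of Theorem \ref{th:mean}}
We choose the digits so that (T2) and (T3) hold in \emph{every} direction. Divide a square of diameter $1/4$ into $L$ equal cells. Choose the $c_i$ independently, with $c_i$ uniform in the concentric half-size square of the $i$-th cell. For large $L$ the resulting self-similar set is separated. With probability tending to $1$ as $L\to\infty$, the following hold, with an absolute $c_*>0$.
\begin{itemize}
\item[(i)] Each strip of width $3/L$ contains at most $\log L$ of the $c_i$.
\item[(ii)] For each $\theta$, at least $c_*L$ of the points $\pi_\theta c_i$ are at distance at least $20/L$ from all the others.
\item[(iii)] At most $L^2\log L$ quadruples satisfy $|c_{i_1}+c_{i_2}-c_{i_3}-c_{i_4}|\le1/L$.
\end{itemize}
Indeed, a set $E$ contains on average $O(L\operatorname{area}E)$ of the points. So (i) follows from Chernoff's bound for a net of $O(L^2)$ wider strips. For fixed $\theta$, each point is isolated at distance $30/L$ with probability bounded below. Moving one point changes the number of isolated points by $O(1)$. So (ii) follows from the bounded differences inequality for a net of $O(L)$ directions. The expected count in (iii) is $O(L^2)$. We fix such digits.

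\emph{We may take $\kappa=1/2$.} Let $e=c_{i_1}+c_{i_2}-c_{i_3}-c_{i_4}$, with independent uniform indices. By (iii) and Cauchy--Schwarz, $e$ lies in a given disc of radius $O(1/L)$ with probability $O(L^{-2}\log L)\le L^{-3/2}$. Suppose that four points of $K$ satisfy $|x_1+x_2-x_3-x_4|\le L^{-n}$. Then each of their first $n$ digit combinations $e$ lies in such a disc, determined by the preceding ones. This event therefore has $\mu^4$-measure at most $L^{-3n/2}$, which gives \eqref{L4} with $\kappa=1/2$. In particular, $m\le7200\log_LN+9$.

\emph{Conditions} (T2) \emph{and} (T3). By (i), applied in each generation, $\nu(I)\le(\log L)^nL^{-n}$ whenever $|I|=L^{-n}$. Hence also $M_n\le\|f_{n+1}\|_\infty\lesssim(\log L)^n$. If all the letters of a word $w$ of length $n$ are isolated as in (ii), then the support of $f_n^w$ meets no other such support. So $M_n\ge c_*^nM_0$, and $M_0\gtrsim1$ by \eqref{planch}. If $L$ is large in terms of $\e$, these bounds imply (T2) and (T3) for all $\theta$ and all large $N$.

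It follows that $|[0,\pi]\setminus\Theta_N|\lesssim N^{-10}$. Since $\sigma\ge N^{-\e}/2$ on $\Theta_N$, the function $1/\sigma$ is integrable. Now integrate $Np_N$. The complement of $\Theta_N$ contributes $O(N^{-9})$. The set $\Theta_N\setminus\Theta_N'$ contributes $\lessapprox N^{-\gamma}$, by Lemma \ref{crude}. On $\Theta_N'$ we have \eqref{pn}. Thus $N\int p_N\,d\theta\to\int2/\sigma\,d\theta$, and \eqref{sandwich} completes the proof.\qed

\section{{\bf Variable ratios}}\label{sec:garnett}

We prove Theorem \ref{th:garnett}. If $\sum a_n<\infty$, then by \eqref{energy} the increasing sequence $\|f_n\|_2$ is bounded for almost every $\theta$, and so $|\pi_\theta K|>0$. From now on assume that $\sum a_n=\infty$.

Let $\nu^0$, $M_n$ and $\sigma$ refer to the self-similar set with the same $c_i$. Fix $\delta>0$, small in terms of $\e$ and $\kappa$. Let $\Theta^R$ be the set of directions such that $1/R\le\sigma\le R$ and $\nu^0(I)\le R|I|^{1-\delta}$ for all intervals $I$. By Corollary \ref{sigma} and \eqref{shmerkin}, it suffices to show that $|\pi_\theta K|=0$ for almost every $\theta\in\Theta^R$. Constants may depend on $R$.

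\subsection{Most generations look self-similar}
Let $N$ run through the powers of $2$, and call $N$ \emph{relevant} if $a_N\ge N^{-1-\e}$. Since $a_n$ is nonincreasing, Cauchy's condensation test gives
\begin{equation}\label{diverge}
\sum_{N\text{ relevant}}Na_N=\infty .
\end{equation}
Fix a large relevant $N$. Call $n\in[N/2,N-H]$ \emph{regular} if $a_{n-12H}\le(1+N^{-1/10})a_{n+H}$. Since $\sum_n\log(a_{n-12H}/a_{n+H})\lesssim H\log N$, all but $N^{0.9}$ of the integers in $[N/2,N]$ are regular.

\begin{lemma}\label{regular}
Let $n$ be regular and $i\in[n-H,n]$. For all $\theta\in\Theta^R$ outside a set of measure $\lesssim N^{-c}$, the integer $i$ is tame and $v_i\ge a_i/(2R)$.
\end{lemma}

\begin{proof}
Condition (T1) has already been dealt with.

For (T3), choose $T$ so large that, for $\theta\in\Theta^R$, an interval of length $10L^{-T}$ meets the projections of at most $L^{2\delta T}$ self-similar pieces of generation $T$. The ratios $\ell_{k+1}/\ell_k$, $k\in[i-m,i]$, tend to $1/L$ as $N\to\infty$. So in this range, for large $N$, an interval of length $\ell_{k+T}$ meets the projections of at most $L^{2\delta T}$ of the descendants of generation $k+T$ of a given piece of generation $k$. Multiplying these bounds, we get $\nu^{(i-m)}(I)\lesssim L^{(2\delta-1)m}$ when $|I|=\ell_i$. This gives (T3).

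It remains to compare $v_i/a_i$ with $\sigma$. Let $h_0=\lfloor c_0\log_LN\rfloor$, with $c_0>0$ small, and let $k=i-7h_0$. Apply Proposition \ref{variance} and \eqref{VV} to the tail starting at generation $i-7h$, with $(7h,h_0)$ in place of $(n,h)$. After rescaling, we get $|v_i-V_{k,i}|\lesssim a_iN^{-c}$ outside a set of measure $\lesssim N^{-c}$.

Next, $V_{k,i}/a_k=\|\tilde f_{7h_0+1}\|_2^2-\|\tilde f_{7h_0}\|_2^2$, where $\tilde f$ refers to the tail starting at generation $k$. By regularity, its lengths $\tilde\ell_j$ satisfy $\sum_j|\tilde\ell_j-L^{-j}|\lesssim N^{-1/10}$. Since $u$ is smooth, these two functions differ from their self-similar counterparts by $O(L^{Ch_0}N^{-1/10})$, uniformly. For small $c_0$ it follows that $V_{k,i}/a_k=M_{7h_0}+O(N^{-c})$. By Corollary \ref{sigma}, $v_i/a_i=\sigma+O(N^{-c})$ outside a set of measure $\lesssim N^{-c}$. This gives (T2) and the lower bound.
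\end{proof}

Given $\theta$, call a regular $n$ \emph{usable} if the conclusion of Lemma \ref{regular} holds for all $i\in[n-m,n]$, and for all but $H/100$ of the integers $i\in[n-H,n]$. A regular $n$ fails to be usable only on a subset of $\Theta^R$ of measure $\lesssim N^{-c}\log N$. We apply Chebyshev's inequality and the Borel--Cantelli lemma. For almost every $\theta\in\Theta^R$ and all large relevant $N$, all but $N/100$ of the integers in $[N/2,N]$ are usable. Lemma \ref{crude} then gives
\begin{equation}\label{twop}
p_{3N/4}+p_{3N/4,N}\lesssim\frac{N^{2\e}}{Na_N}.
\end{equation}
If $a_N\ge N^{3\e-1}$ for infinitely many $N$, this already shows that $|\pi_\theta K|=0$.

\subsection{The borderline case}
We may now assume that $a_n\lesssim n^{3\e-1}$. Let $N$ be large and relevant. Then $\sum_{i\le N}a_i\lesssim N^{3\e}$ and $Na_N\ge N^{-\e}$. So Lemma \ref{jumps} applies to each $i\in[n-m,n]$, on the set of directions for which $n$ is usable. Using Chebyshev and Borel--Cantelli again, we have, for almost every $\theta\in\Theta^R$ and all large relevant $N$,
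$$\sum_{n\text{ usable}}\ \sum_{i=n-m}^nT_i\lessapprox N^{\gamma-\eta}.$$
Go down from $3N/4$ to $N/2$. Use Lemma \ref{laplace} at the usable steps, and $g_{n+1}\le g_n$ at the others. For $s\le N^{\gamma/2}$ the total error is $\lessapprox N^{2\gamma-\eta}$, and we obtain
\begin{equation}\label{block}
g_{3N/4}(s)\le g_{N/2}(s')+N^{-\gamma},\qquad\frac1{s'}=\frac1s+cNa_N .
\end{equation}
To handle larger $s$, apply Lemma \ref{small} with $\lambda=N^{-\gamma/4}$, together with \eqref{twop}:
$$g_N(s)\le p_N\le\frac{g_{3N/4}(N^{\gamma/2})}{1-e^{-N^{\gamma/4}}}+C\lambda N^{6\e}\le g_{3N/4}(N^{\gamma/2})+N^{-\gamma/5}.$$
Since $g_{N/2}$ is increasing, we conclude that for \emph{all} $s\in(0,\infty]$,
$$g_N(s)\le g_{N/2}(s')+2N^{-\gamma/5},$$
with $s'$ as in \eqref{block}. If $N$ is not relevant, we use only $g_N(s)\le g_{N/2}(s)$.

Start from $s=\infty$ at $N_1$ and descend to a large $N_0$. Since $g_{N_0}(s)\le s$, we get
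$$|\pi_\theta K|\le p_{N_1}\le\Bigl(c\sum_{\substack{N_0<N\le N_1\\ N\text{ relevant}}}Na_N\Bigr)^{-1}+CN_0^{-\gamma/5}.$$
Let $N_1\to\infty$, using \eqref{diverge}, and then let $N_0\to\infty$. Theorem \ref{th:garnett} is proved.\qed

\section{{\bf Two standard lemmas}}\label{sec:lemmas}

\subsection{The $L^4$ estimate}
To prove \eqref{L4} we use the counting argument of Erd\H{o}s and Kahane; see \cite{PSS}. Since $\mu(B(x,r))\lesssim r$, we have $\int_{|\xi|\le R}|\hat\mu|^2\lesssim R$. By H\"older's inequality, it is enough to find $p>4$ such that
$$\int_{|\xi|\le1/\ell_n}|\hat\mu|^p\lesssim\ell_n^{-1/2}.$$
After relabeling and a linear change of variables, we may assume that $c_2-c_1=(2\pi,0)$ and $c_3-c_1=(0,2\pi)$. Put $d_k=\ell_k-\ell_{k+1}$. Then
$$|\hat\mu(\xi)|\le\prod_k\bigl(1-c\operatorname{dist}(d_k\xi,\Z^2)^2\bigr).$$

Let $z_k\in\Z^2$ be nearest to $d_k\xi$. There are $O(1)$ choices for $z_n$, and $z_0$ confines $\xi$ to a set of area $O(1)$. The ratios $d_k/d_{k+1}$ are bounded, so given $z_{k+1}$ there are at most $B=O(1)$ choices for $z_k$. For a small constant $b$, at most one of these choices is compatible with both $d_k\xi$ and $d_{k+1}\xi$ being within $b$ of $\Z^2$. Any other choice forces the $k$-th or the $(k+1)$-st factor to be at most $1-cb^2$. Each factor is charged at most twice. Summing over all sequences $(z_k)$, we get
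$$\int_{|\xi|\le1/\ell_n}|\hat\mu|^p\lesssim\bigl(1+B(1-cb^2)^{p/2}\bigr)^n\le L^{n/4}\le\ell_n^{-1/2}$$
for large $p$. The constants are the same for all tails.\qed

\subsection{Proof of Lemma \ref{slide}}
The set of $\theta\in[0,\pi]$ with $|\pi_\theta e|\le d$ consists of at most two intervals $J$, each of length $\lesssim d/|e|$. On them $|\partial_\theta\pi_\theta e|\ge|e|/2$. If $J$ meets $\Theta$, pick $\theta_0\in J\cap\Theta$. Then
$$\int_JF_\theta(\pi_\theta e)\,d\theta\le\int_JF_{\theta_0}(\pi_\theta e)\,d\theta+D|J|^2\lesssim\frac B{|e|}+\frac{Dd^2}{|e|^2}.\qquad\qed$$

\section{{\bf Discussion}}

\subsection{Typical directions and the average}
For the gasket and the four-corner set, Theorem \ref{th:law} shows that the median of $|\pi_\theta K_n|$ has order $1/n$. The extra logarithm of \cite{BaV} therefore comes from a set of directions whose measure tends to zero. Our argument does not give the asymptotics of $\Fav(K_n)$ for these two sets. For that one would need precise control of the directions where $\sigma$ is small or where (T3) fails.

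\subsection{Other ratios, and other sets}
Theorem \ref{th:garnett} does not cover ratios that oscillate around $1/L$. The monotonicity of $a_n$ was used to find long, almost self-similar stretches that carry the divergence of $\sum a_n$. Only on such stretches could we appeal to the theorems of Besicovitch and Shmerkin. We expect the same criterion in general. Nor do we settle whether positive Favard length implies positive analytic capacity for arbitrary compact sets. The estimate \eqref{L4}, on which everything above rests, fails for a set that resembles a line over a long range of scales.

\end{document}
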